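# Fourier decay of equilibrium states in variable negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\phi$ be a smooth transitive Anosov flow with no global cross-section, such as the geodesic flow of a closed negatively curved manifold. We prove that the equilibrium state of every Hölder potential has power Fourier decay in every smooth chart. No assumption is made on the dimension, the pinching, or the regularity of the invariant foliations. The same conclusion holds for suspensions, and hence for Anosov diffeomorphisms, unless the dynamics has a smooth linear factor.

## 1. Introduction

### 1.1 State of the art

A measure $\nu$ on $\mathbb R^d$ has *power Fourier decay* if $|\widehat\nu(\xi)|\le C|\xi|^{-\varepsilon}$ for some $\varepsilon>0$. On a manifold, one asks for this bound, with a single exponent, after localizing in any smooth chart. In Leclerc's terminology [Le23a], the measure then has *positive lower Fourier dimension*. Linear toral automorphisms show that hyperbolicity alone does not give this property. Since the work of Bourgain and Dyatlov [BD17], nonlinearity has been expected to give it.

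For geodesic flows, this has been confirmed in constant curvature. Patterson–Sullivan measures were treated on surfaces in [BD17], for Kleinian Schottky groups by Li, Naud and Pan [LNP21], and in all dimensions by Baker, Khalil and Sahlsten [BKS24]. Explicit exponents appear in [LS26]. Leclerc [Le23a] obtained decay for equilibrium states on convex-cocompact hyperbolic surfaces when the potential is everywhere smaller than its pressure, by reducing to Li's theorem on stationary measures [Li22].

These proofs use a smooth conformal action on the boundary at infinity. In variable curvature, stable holonomies are in general only Hölder, and the expansion is not conformal. The closest results we know of are Leclerc's theorems on bunched solenoids [Le23b] and on nonlinear area-preserving Axiom A surface diffeomorphisms [Le25]. Both have one unstable direction. See also [LR26] for SRB measures of skew products.

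### 1.2 The setting and the results

Throughout, $\phi$ is a transitive $C^\infty$ Anosov flow on a closed manifold $M$, and $m_F$ is the equilibrium state of a Hölder potential $F$. A *global cross-section* is a closed hypersurface which is transverse to the flow and meets every orbit.

**Theorem 1.1.** *Suppose that $\phi$ has no global cross-section. There exist $r\in\mathbb N$ and $\varepsilon>0$ with the following property. For all $R\ge1$ and $\alpha\in(0,1]$ there is $C$ such that*
$$\Big|\int_M e^{i\xi\psi}\chi\,dm_F\Big|\le C|\xi|^{-\alpha\varepsilon}\qquad(\xi\in\mathbb R^*)$$
*whenever $\|\chi\|_{C^\alpha}\le1$, $\|\psi\|_{C^r}\le R$, and $|d\psi|\ge1/R$ on the support of $\chi$.*

By Stokes' formula, a contact flow has no global cross-section. Taking for $\psi$ the linear forms in a chart, we obtain the following.

**Corollary 1.2.** *For the geodesic flow of any closed negatively curved manifold, the equilibrium state of every Hölder potential has positive lower Fourier dimension. In particular, so does the Bowen–Margulis measure.*

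The theorem follows from a description of the only possible obstruction.

**Definition 1.3.** A *stable first integral* is a $C^\infty$ function on an open subset of $M$ which is locally constant along weak stable leaves. A *stable linear factor* is a locally constant sheaf on $M$ of nonzero finite-dimensional spaces of germs of stable first integrals, taken modulo constants. A *linear factor* is a stable linear factor of $\phi$ or of the reversed flow.

**Theorem 1.4.** *The conclusion of Theorem 1.1 holds whenever $\phi$ has no linear factor. A flow with a linear factor has a global cross-section.*

**Remark 1.5.** Some hypothesis is necessary. For the suspension of a hyperbolic toral automorphism, the unstable coordinates form a linear factor. The Fourier coefficients of an invariant measure are constant along dual orbits, so only Lebesgue measure has decay. Remark 5.3 gives a simple criterion for nonlinear Anosov diffeomorphisms.

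**Remark 1.6.** The constants $r$ and $\varepsilon$ are not effective. We use the fact that Markov rectangles have interior, so convex-cocompact manifolds of infinite volume are not covered.

### 1.3 Strategy

We follow the scheme of averaging, flattening and separation from [BKS24], which builds on [Kh26]. Here the frequencies are functions living on different unstable leaves, so the last two steps need new proofs.

Section 3 shows that few phases can have a large oscillatory integral. It combines the counting of Erdős and Kahane [Ka71] with a cancellation argument in the spirit of Dolgopyat [Do98]. The roughness of the holonomies is recorded by jets of stable leaves, an idea which comes from the templates of Tsujii–Zhang [TZ23] and Eskin–Potrie–Zhang [EPZ23].

It then remains to produce many distinct phases from $\psi$. Moving the unstable leaf does this, unless $\psi$ is almost a sum of first integrals of the two foliations. In that case we iterate the flow, and Section 4 shows that too many coincidences among the iterates would create a linear factor. The passage from an affine structure to a cross-section is in the spirit of Plante [Pl81].

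## 2. Preliminaries

The constants $C,c>0$ may depend on $\phi$, $F$ and previously fixed parameters, but never on the large integer $m$ or on $\xi$. A family of smooth maps is *bounded* if it is bounded in every $C^r$ norm. We write $\mathrm J^d_p$ for the $d$-jet at $p$.

### 2.1 Markov coding

Fix a Markov partition [Bo73, Ra73]. Each rectangle is the closure of its interior in a smooth transversal. The traces of weak leaves on a transversal are called *plaques*.

The coding is by an irreducible subshift whose letters are the edges of a graph. All concatenations are understood to be admissible. A sequence consists of a past $x$ and a future $y$, and codes a point $\pi(x,y)$. We write $y|j$ for the first $j$ letters of $y$. For a word $W$, we put $S_Wg(y)=g(Wy)$ and let $\operatorname{osc}_W$ denote oscillation on the cylinder $[W]$.

After refining the partition, each transversal has coordinates $(u,s)$ in a product of balls $B^u\times B^s$, and there are $\theta<1<\Lambda$ with the following standard properties.

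- The unstable plaque of $x$ is a graph $s=\zeta_x(u)$. These graphs form a bounded family. If $x,x'$ share their last $n$ letters, then $\|\zeta_x-\zeta_{x'}\|_{C^r}\le C_r\theta^n$. The same holds for stable plaques.
- Let $u_x(y)$ be the $u$-coordinate of $\pi(x,y)$. Then $u_x(ey)=f_{x,e}(u_{xe}(y))$, for a bounded family of embeddings $f_{x,e}:B^u\to\operatorname{int}B^u$ with $\|Df_{x,e}\|\le\theta$ and $\|(Df_{x,e})^{-1}\|\le\Lambda$. All derivatives of their compositions $f_{x,W}$ are $O(\theta^{|W|})$.
- The image $P_x$ of $u_x$ is the closure of its interior, and lies in a fixed compact subset of $\operatorname{int}B^u$.

The measure $m_F$ is the normalized image of $\mu\otimes dt$, where $\mu$ is a Gibbs measure [BR75]. Probabilities refer to $\mu$. Given the letters on one side of a word $W$, its probability is comparable to $\mu[W]$. After increasing $\theta$, we also have:

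$$\text{given a block of $n$ letters, its two sides are independent up to a factor } 1+O(\theta^n).\tag{2.1}$$

We will often use the following *avoidance principle*. Suppose that, at certain times, the letters read so far designate a word of length $L$. The probability that there are $n$ such times and that none is followed by its designated word is at most $Ce^{-cn}$, where $c=c(L)>0$.

Let $\Psi$ be the set of polynomials in $(u,s)$ whose partial derivatives of all orders, at some point of $B^u\times B^s$, are at most $1$ in absolute value. This family is bounded, regardless of the degree. Our class of phases is
$$\mathcal G=\{\,y\mapsto\psi(\pi(x,Wy))\ :\ \psi\in\Psi,\ x\text{ a past},\ W\text{ a word}\,\}.$$
Each element of $\mathcal G$ has the form $\psi'\circ u_{x'}$, with $\psi'$ in a fixed bounded family.

### 2.2 Smooth cocycles

A *section* is a smooth map $\varphi:B^u\to\mathbb R^D$. A *cocycle* is a family of operators
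$$T_{x,e}\varphi=M_{x,e}\cdot\varphi\circ f_{x,e},$$
where the matrix functions $M_{x,e}^{\pm1}$ form a bounded family.

Given $x$ and $y$, let $x_j$ be the past $x$ followed by $y|j$, and let $u_j\in P_{x_j}$ be the point coded by the rest of $y$. Let $T_j$ be the operator at step $j$. For a section at time $j$, put $|\varphi_j|=\sup_{P_{x_j}}|\varphi_j|$.

**Lemma 2.1 (Smoothing lemma).** *Let $\vartheta>0$, and let $r$ be large enough. If $\varphi_{j+1}=T_j\varphi_j+h_j$, then*
$$\|\varphi_n\|_{C^r}\le C\vartheta^n\|\varphi_0\|_{C^r}+C\sum_{j<n}\vartheta^{n-j}\big(|\varphi_j|+\|h_j\|_{C^r}\big).$$

*Proof.* Let $|W|=L$ and $p\in u_x[W]$. Subtracting from $\varphi$ its Taylor polynomial at $p$ and applying the chain rule gives
$$\|T_{x,W}\varphi\|_{C^r}\le C_r(\Lambda_1\theta^r)^L\|\varphi\|_{C^r}+C_{r,L}|\mathrm J_p^{r-1}\varphi|,\tag{2.2}$$
where $\Lambda_1=1+2\sup\|M_{x,e}\|$ does not depend on $r$. Moreover, for every $\eta>0$,
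$$|\mathrm J_p^{r-1}\varphi|\le\eta\|\varphi\|_{C^r}+C_{r,\eta}\sup_{P_x}|\varphi|\qquad(p\in P_x).\tag{2.3}$$
Otherwise, Arzelà–Ascoli would produce a $C^{r-1}$ map which vanishes on some $P_x$ and has a nonzero jet at a point of $P_x$. This is impossible, since $P_x$ is the closure of its interior.

Take $r$ with $\Lambda_1\theta^r<\vartheta$, then $L$ large and $\eta$ small, and iterate over blocks of length $L$. ∎

**Lemma 2.2 (Wronskian lemma).** *Let $V$ be a space of dimension $N$ which parametrizes smooth maps linearly. Let $K^i_p\subset V$ be the kernel of $\mathrm J^i_p$.*

1. *If $K_p^i=K_p^{i+1}$ has constant dimension on a connected open set, then it does not depend on $p$ there.*
2. *If $K^d_{p_0}=0$ for some $d$, then $K_p^{N-1}=0$ on a dense open subset of a neighbourhood of $p_0$.*

*Proof.* For (1), take a smooth section $p\mapsto v(p)$ of $K^{i+1}$ and differentiate the identity $\mathrm J_p^i(v(p))=0$. This shows that the derivatives of $v$ lie in $K^i$, so the subspace is constant.

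For (2), note that $K^d_p=0$ near $p_0$. On a dense open subset, the dimensions of $K^0,\dots,K^N$ are locally constant, and $K^0\ne V$. If $K^i=K^{i+1}$ there, its elements vanish locally by (1), so $K^i=0$. The dimensions therefore decrease strictly until they reach $0$. ∎

**Lemma 2.3 (Recurrence lemma).** *Fix a cocycle, $N$, $B$, constants $(C_r)$, and $\epsilon>0$. There exist $c>0$ and $(C_r')$ such that the following holds for large $m$.*

*Let $V$ be a normed space of sections, of dimension $N$, whose unit vectors satisfy $\|\varphi\|_{C^r}\le C_re^{Bm}$ and $\inf|\varphi|\ge e^{-Bm}$. Put $\varphi_0=\varphi$ and $\varphi_{j+1}=T_j\varphi_j$. Given $x$ and $y|m$, with probability at least $1-e^{-cm}$, all but $\epsilon m$ of the times $j\in[m,Bm]$ satisfy*
$$\|\varphi_j\|_{C^r}\le C_r'\,|\mathrm J^{N-1}_{u_j}\varphi_j|\qquad\text{for all }\varphi\in V\text{ and all }r.\tag{2.4}$$

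*Proof.* We begin with a volume argument, as in [CM97]. The norms $\Lambda_1^{-j}|\varphi_j|$ on $V$ decrease with $j$, by a total factor of at most $e^{Cm}$ up to time $2Bm$. Put
$$a_j=\log\sup_\varphi\frac{\Lambda_1|\varphi_j|}{|\varphi_{j+1}|}\ge0 .$$
At step $j$, the volume of the unit ball grows by a factor of at least $e^{a_j}/N$. Hence $\sum_{j\le2Bm}a_j\le Cm$. By the maximal inequality, for large $A$, all but $\epsilon m/4$ of the times $j\in[m,Bm]$ satisfy
$$|\varphi_{j-i}|\le e^{Ai}|\varphi_j|\quad(i\le j),\qquad|\varphi_{j+i}|\ge e^{-Ai}|\varphi_j|\quad(i\le m)$$
for all $\varphi\in V$.

At such a time, the first inequality and Lemma 2.1 give property (a) below. The second inequality and (2.2) then give (b), with $p=u_j$ and suitable constants $d,\kappa$.

(a) $\|\varphi_j\|_{C^r}\le C_r''|\varphi_j|$ for all $\varphi$ and $r$.

(b) There is $p\in P_{x_j}$ such that $|\mathrm J^d_p\varphi_j|\ge\kappa|\varphi_j|$ for all $\varphi$.

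Call $j$ *ready* if (a) and (b) hold. This depends only on $y|j$. At ready times, Auerbach bases for the norm $|\varphi_j|$ range over a precompact subset of $(C^\infty)^N$, and (b) passes to limits. By Lemma 2.2(2) and compactness, there are $L$ and $\kappa'>0$ with the following property. Every ready time designates a word of length $L$ such that, if $y$ continues with this word, then $|\mathrm J_{u_j}^{N-1}\varphi_j|\ge\kappa'|\varphi_j|$ for all $\varphi$. Call this event a *success*.

The cocycle acts invertibly on jets, with uniform bounds. So, for any fixed $\ell$, (2.4) holds during the $2\ell$ steps after a success.

Cut $[m,Bm]$ into blocks of length $\ell$. The blocks in which fewer than half of the times are ready have total length at most $\epsilon m/2$. Given the preceding letters, the probability that a block has at least half of its times ready but contains no success is at most $Ce^{-c\ell}$. For large $\ell$, such blocks have total length at most $\epsilon m/4$, outside an exponentially unlikely event. The lemma follows. ∎

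### 2.3 Jets of stable leaves

Given a past $x$, we use the coordinates $(u,\sigma)$, where $\sigma=s-\zeta_x(u)$. The inverse return maps take the form
$$(u,\sigma)\longmapsto\big(f_{x,e}(u)+O(\sigma),\ b(u)\sigma+O(\sigma^2)\big),\qquad b(u)\text{ invertible}.\tag{2.5}$$
The stable plaque through $(u,0)$ is a graph over $\sigma$, with Taylor series $u+\sum\gamma_\alpha\sigma^\alpha$. Give the entries of $\gamma_\alpha$ the weight $|\alpha|$.

Fix $k$. Let $\ell_x(y)\in\mathbb R^D$ list all monomials of weight at most $k$ in these entries, including $1$, for the stable plaque of $y$. For a section $\varphi$, put
$$\langle\varphi\rangle_x(y)=\varphi(u_x(y))\cdot\ell_x(y).$$
The properties of stable plaques give
$$\operatorname{osc}_W\langle\varphi\rangle_x\le C\theta^{|W|}\|\varphi\|_{C^1}.\tag{2.6}$$

**Lemma 2.4 (Linearization lemma).**

1. *There is a cocycle such that $S_e\langle\varphi\rangle_x=\langle T_{x,e}\varphi\rangle_{xe}$.*
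2. *For every $g\in\mathcal G$, every word $W$ and every past $x'$, we have $S_Wg=\langle\varphi\rangle_{x'W}+O(\theta^{k|W|})$, with $\varphi$ in a bounded family.*

*Proof.* Restrict (2.5) to a stable plaque. The Taylor coefficients of order $i$ of its first component are polynomials of weight at most $i$. Those of its second component have weight at most $i-1$, and so do those of the inverse of the second component. The new $\gamma_\alpha$ is therefore a polynomial of weight at most $|\alpha|$, with coefficients smooth in $u$. The forward map has the same form. This proves (1).

For (2), write $S_Wg=\psi'\circ u_{xW}$. In the coordinates of $x'W$, the plaque of $xW$ is $\sigma=\zeta(u)$, where $\zeta=O(\theta^{|W|})$ in every $C^r$. Let $u(t)$ be the $u$-coordinate of the intersection of the stable plaque with $\sigma=t\zeta(u)$. The $i$-th derivative of $\psi'(u(t))$ at $t=0$ is a polynomial of weight at most $i$, with coefficients smooth in $u(0)$. The derivative of order $k+1$ is $O(\theta^{k|W|})$ on $[0,1]$. Apply Taylor's formula. ∎

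## 3. Resonant phases are sparse

### 3.1 Good times

Along a future $y$, write $\operatorname{osc}_j$ for $\operatorname{osc}_{y|j}$. The difference of two phases is only Hölder, so its oscillation could in principle collapse from one scale to the next. The next proposition limits such collapses. It is essential that $C_0$ does not depend on $\epsilon$.

**Proposition 3.1.** *For every $B\ge4$ there are $N$ and $C_0\ge1$ with the following property. For every $\epsilon>0$ there are $C_*\ge1$ and $c>0$ such that, for large $m$ and every word $U$ of length $2m$:*

1. *On $[U]$, every $g\in\mathcal G$ is within $e^{-Bm}$ of a fixed space of functions of dimension at most $N$.*
2. *Given $y\in[U]$, with probability at least $1-e^{-cm}$, all but $\epsilon m$ of the times in $[2m,Bm]$ can be declared good in such a way that*
$$\operatorname{osc}_{(y|j)a}h\le C_*\big(\theta^{|a|}\operatorname{osc}_jh+e^{-Bm}\big),\tag{3.1}$$
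$$\operatorname{osc}_jh\le C_*C_0^{\,j'-j}\big(\operatorname{osc}_{j'}h+e^{-Bm}\big)\tag{3.2}$$
*for all $h\in\mathcal G-\mathcal G$, all words $a$, and all good times $j\le j'$.*

*Proof.* Choose $k$ with $\theta^k\le e^{-B-1}$. Call $\varphi$ a *relation* for $x$ if $\langle\varphi\rangle_x=0$. Let $\rho$ be the largest number of relations, over all $x$, which are linearly independent at some point of $P_x$.

Relations are preserved by the cocycle. By zooming in on such a point, we find a past $x_*$, which can precede $U$, with $\rho$ relations that are independent on all of $B^u$. Let $\Omega_j$ be the exterior product of their images at time $j$ along $y$, with $\Omega_j=1$ if $\rho=0$. Let $R_j$ be the subbundle they span.

Apply Lemma 2.4(2) to $x_*$ and the first $m$ letters of $U$. Replace the resulting section by its Taylor polynomial of degree $k$ at a point coded by the next $m$ letters. Thus every $g\in\mathcal G$ is represented on $[U]$, up to $e^{-Bm}$, by a bounded element of the space $V$ of polynomial sections of degree at most $k$ at time $m$. This proves (1) with $N=\dim V$.

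For $\varphi\in V$ with iterates $\varphi_j$, put
$$\Phi_j=(\varphi_j\wedge\Omega_j,\ \varpi\varphi).$$
The second component is a constant section with values in $V$. Here $\varpi=e^{-B_1m}$, with $B_1$ so large that $\varpi\le e^{-Bm}\inf|\Omega_j|$ for $j\le Bm$. Both $\Omega_j$ and $\Phi_j$ evolve by cocycles. Define
$$\mathcal N_j(\varphi)=|\mathrm J_{u_j}^{N-1}\Phi_j|\,/\,|\Omega_j(u_j)|.$$
Since cocycles are invertible on jets, $\mathcal N_j\le C_0\,\mathcal N_{j+1}$, where $C_0$ depends only on $k$.

Apply Lemma 2.3, starting at time $m$, to the line spanned by $\Omega_m$ and to the space of the $\Phi_m$. Declare $j$ good if (2.4) holds for $\Phi$ at time $j$ and for $\Omega$ at time $j-L$, where $L$ is a large constant. At a good time, $\Omega_j/|\Omega_j(u_j)|$ lies in a bounded family and is bounded away from zero on $B^u$.

Let $\varphi_j^\perp$ be the component of $\varphi_j$ orthogonal to $R_j$. It represents the same function as $\varphi_j$, and it is recovered from $\varphi_j\wedge\Omega_j$ by contraction with $\Omega_j/|\Omega_j|^2$. So (2.4) and (2.3) give, at good times,
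$$\|\varphi_j^\perp\|_{C^r}\le C_r\mathcal N_j(\varphi),\qquad\mathcal N_j(\varphi)\le C\big(|\varphi_j^\perp|+e^{-Bm}\|\varphi\|\big).\tag{3.3}$$
We claim that, at good times,
$$\mathcal N_j(\varphi)\le C\big(\sup|\langle\varphi_j\rangle|+e^{-Bm}\|\varphi\|\big).\tag{3.4}$$
If not, normalize $\mathcal N_j(\varphi)=1$ and pass to a $C^\infty$ limit along a sequence of counterexamples. We obtain a past $x$, a smooth subbundle of rank $\rho$ whose sections are relations for $x$, and a further relation orthogonal to it. By (3.3), the last relation is nonzero somewhere on $P_x$. This contradicts the choice of $\rho$.

Finally, let $\varphi\in V$ represent $h-h(y)$ up to $2e^{-Bm}$. Then (3.1) follows from (2.6), (3.3) and (3.4). Inequality (3.2) follows from (3.3), (3.4) and $\mathcal N_j\le C_0^{j'-j}\mathcal N_{j'}$. ∎

### 3.2 The flattening theorem

**Theorem 3.2.** *Let $K\ge1$ and $\eta>0$. There is $c>0$ such that, for large $m$ and $1\le\xi\le e^{3Km}$, one can attach to every future $y$ a set $\mathcal S_y\subset\mathcal G$ with the following properties.*

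1. *For every $g\in\mathcal G$ and every word $U$ of length $3m$,*
$$|\mathbb E(e^{i\xi g}\mid U)|^2\le e^{-cm}+\mathbb P(g\in\mathcal S_y\mid U).$$
2. *Given $y|2m$, with probability at least $1-e^{-cm}$, the set $\mathcal S_y$ is covered by $e^{\eta m}$ sets of diameter at most $1/\xi$ for the seminorm $\operatorname{osc}_{3m}$.*

*Proof.* Choose an integer $B\ge6K+1$ with $\theta^{B-1}\le e^{-3K-1}$. Apply Proposition 3.1, with a small $\epsilon$ to be chosen below. Put $\tau=\theta^{1/2}$ and $\kappa=1/(2C_*C_0)$.

*Step 1: resonant times.* Write $\mathbb E_j$ for expectation given $y|j$. Define
$$Z_j=\mathbb E_je^{i\xi g},\qquad H_j=(1-\tau)\sum_{p\ge0}\tau^p\,\mathbb E_j|Z_{j+p}|^2 .$$
Then $H_j=(1-\tau)|Z_j|^2+\tau\mathbb E_jH_{j+1}$ is positive, and
$$|Z_j|^2\le H_j\le\mathbb E_jH_{j+1}\le1.$$
Setting $\lambda_j=H_j/\mathbb E_jH_{j+1}$ and iterating, we get
$$|Z_{3m}|^2\le\mathbb E_{3m}\prod_{j=3m}^{Bm}\lambda_j .$$
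Say that $g$ is *resonant* at $j$ if $\lambda_j\ge1-\delta$, where $\delta>0$ is chosen in Step 2. Let $\mathcal S_y$ consist of the phases which are resonant at all but $\epsilon m$ of the times in $[3m,Bm]$. Then (1) holds. At a resonant time we have $\mathbb E_jH_{j+1}\le(1+C\delta)|Z_j|^2$. Hence $Z_j\neq0$ and
$$\mathbb E_j|Z_{j+p}-Z_j|^2\le C\delta\tau^{-p}|Z_j|^2\qquad(p\ge1).\tag{3.5}$$

*Step 2: a gap.* We claim that, for small $\delta$, if $g$ and $g'$ are both resonant at a good time $j$, then
$$\xi\operatorname{osc}_j(g'-g)\le1\ \Longrightarrow\ \xi\operatorname{osc}_j(g'-g)\le\kappa.\tag{3.6}$$
Put $w=\xi S_{y|j}(g'-g)$. By (3.1), $\operatorname{osc}_aw\le C_*(\theta^{|a|}+1/\xi)$. Trivially, $\operatorname{osc}_aw\le C\xi\theta^{|a|}$. Together these give $\operatorname{osc}_aw\le C\tau^{|a|}$.

Let $|a|=L$ and $z\in[a]$. On $[a]$ we can write
$$e^{iw}=e^{iw(z)}+\sum_{p>L}w_p,$$
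where $w_p$ depends on $p$ letters and $|w_p|\le C\tau^p$. Let $Z'$ be the martingale of $g'$. Using (3.5) in each term, we find that on the cylinder $(y|j)a$,
$$Z'_{j+L}=Z_j\big(e^{iw(z)}+O(\tau^L)+O_L(\delta^{1/2})\big).$$
But (3.5) for $g'$ gives $Z'_{j+L}=Z'_j(1+O_L(\delta^{1/2}))$. So $e^{iw}$ is constant up to $O(\tau^L)+O_L(\delta^{1/2})$. Since $w$ has oscillation at most $1$, taking $L$ large and then $\delta$ small proves (3.6).

*Step 3: counting.* Fix $y$ as in Proposition 3.1(2). Split $\mathcal S_y$ according to the set $\mathcal T\subset[3m,Bm]$ of times which are both good and resonant. For small $\epsilon$, there are at most $e^{\eta m/2}$ parts. Fix one of them.

For $j\in\mathcal T$, (3.6) shows that the condition $\xi\operatorname{osc}_j(g-g')\le1$ defines an equivalence relation. At the last time of $\mathcal T$ there is a single class, by the choice of $B$.

Let $j<j'$ be consecutive in $\mathcal T$. By (3.6) and (3.2), a class at time $j'$ has $\operatorname{osc}_j$-diameter at most $C_0^{j'-j-1}/\xi$. If $j'=j+1$, it does not split. In general, Proposition 3.1(1) shows that it splits into at most $C_1^{j'-j-1}$ classes, where $C_1$ depends only on $N$ and $C_0$. So there are at most $C_1^{2\epsilon m}$ classes at the first time $j_1$ of $\mathcal T$.

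There is a good time $j_0\le3m$ with $j_1-j_0\le4\epsilon m$, and $\operatorname{osc}_{3m}\le\operatorname{osc}_{j_0}$. One more application of (3.2) covers our part by $C_1^{6\epsilon m}$ sets of $\operatorname{osc}_{3m}$-diameter at most $1/\xi$. Since $C_1$ does not depend on $\epsilon$, this proves (2) for small $\epsilon$. ∎

## 4. First integrals and linear factors

### 4.1 Formal first integrals

A *$k$-jet* along an unstable plaque is an expression $G=\sum_{|\alpha|\le k}G_\alpha(u)\sigma^\alpha$. We put
$$\|G\|_r=\|dG_0\|_{C^r}+\sum_{\alpha\ne0}\|G_\alpha\|_{C^r}.$$
Its *defect* $\operatorname{def}G$ is the supremum, over all $u\in B^u$, of the absolute values of the Taylor coefficients of orders $1,\dots,k$ of $G$ along the stable plaque through $(u,0)$.

A *chain* is a sequence of uniformly smooth transversal charts whose inverse transition maps have the form (2.5), each contracting its plaque into the previous one by a factor $\theta$. Extending a past letter by letter gives a chain. So does following any forward orbit with charts centred on it.

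Along a chain, we push $G$ forward and truncate at order $k$. This gives jets $G^j$. The numbers $o_j=\sup_{B^u}|dG_0^j|$ decrease, and $\operatorname{def}G^{j+1}\le C\operatorname{def}G^j$.

**Lemma 4.1 (Growth lemma).** *For all $k,r$ and $\vartheta>0$, there are $r'$ and $C$ such that*
$$\|G^n\|_r\le C\vartheta^n\|G^0\|_{r'}+C\sum_{j\le n}\vartheta^{n-j}\big(o_j+\operatorname{def}G^j\big).$$

*Proof.* Lemma 2.1 holds along any chain, with the same proof, if suprema are taken over $B^u$. It applies directly to $dG_0^j$.

The coefficients of order $i\ge1$ evolve by a cocycle, plus a forcing term. By (2.5), the forcing involves at most $k$ derivatives of $dG_0$ and of the coefficients of orders $1,\dots,i-1$. By the definition of the defect, the supremum of the coefficients of order $i$ is bounded by the defect plus the $C^k$ norms of those same lower-order terms. The result follows from Lemma 2.1 by induction on $i$, since $\vartheta$ and $r$ are arbitrary at each stage. ∎

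The next lemma says that a formal first integral along one plaque is smooth on distant plaques. We fix a small product neighbourhood of each rectangle.

**Lemma 4.2 (Transport lemma).** *For every $l$ there are $k,r,c,C$ with the following property. Let $G$ be a $k$-jet along the plaque of a past, with $\|G\|_r\le1$ and $\operatorname{def}G\le\epsilon\le1$. Extend $G_0$ to a function $v$ which is constant on stable plaques. Then, on every unstable plaque of the neighbourhood, $v$ is within $C\epsilon^c$ of a function whose differential has $C^l$ norm at most $C$.*

*Proof.* Let $p'$ be a point of such a plaque, and let $p$ be the point of the original plaque on the same stable plaque. Follow the forward orbit of $p$ with a chain. By Lemma 4.1, the jets $G^n$ stay bounded, in any prescribed norm, as long as $C^n\epsilon\le1$.

Increase $\Lambda$ so that the derivatives of order $i$ of the $n$-step transition map are $O(\Lambda^{in})$. This map sends the unstable ball of radius $\delta=\Lambda^{-2n}$ about $p'$ to within $C\theta^n$ of the $n$-th plaque. On the image of the ball,
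$$v=G^n+O(\theta^{kn}+C^n\epsilon).$$
Put $q=2l+4$. Pulled back to the ball, $G^n$ has derivatives of order $q$ of size $O(\Lambda^{qn})$. It is therefore within $C\delta^{q/2}$ of a polynomial of degree less than $q$.

Take $k$ with $\theta^k\le\Lambda^{-q}$. We conclude that $v$ is within $C\delta^{l+2}$ of such a polynomial on every unstable ball of radius $\delta\ge\epsilon^c$. Let $v_\delta$ be the convolution of $v$, at scale $\delta$, with a compactly supported kernel which reproduces these polynomials. Then
$$\|v-v_\delta\|_\infty\le C\delta^{l+2},\qquad\|v_\delta-v_{2\delta}\|_{C^{l+1}}\le C\delta .$$
Summing over dyadic scales down to $\epsilon^c$ proves the lemma. ∎

In particular, if $G_0$ extends to jets of all orders with zero defect, then $v$ is uniformly smooth along both families of plaques. By Journé's lemma [Jo88], it is a stable first integral.

### 4.2 Rigidity

Fix $A>0$. For $p\in M$, let $\mathcal Q(p)$ be the space of functions $v$ on the strong unstable leaf of $p$, modulo constants, such that:

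- $v$ is locally the restriction of a stable first integral;
- for every $r$, the $C^r$ norm of $d(v\circ\phi_t)$ on the unit unstable ball about $\phi_{-t}p$ is $O(e^{At})$ as $t\to+\infty$.

These functions play the role of polynomials of bounded degree. The space $\mathcal Q(p)$ depends only on the leaf, and is equivariant under the flow. If $dv$ vanishes at $p$ to a large enough order depending on $A$, then Taylor's formula at $\phi_{-t}p$ shows that $v$ is constant. So $\mathcal Q(p)$ has bounded dimension, and its elements are determined by a jet of fixed order at any point.

Consider a transversal with product structure $\mathsf U\times\mathsf S$. We extend the symbolic notation, so that $y\in\mathsf U$ labels stable plaques and $x\in\mathsf S$ labels unstable plaques. Each $x$ gives a space $\mathcal Q(x)$ of functions on $\mathsf U$. They are all smooth for the smooth structure of any one unstable plaque. Let $\mathcal Q_y(x)$ be the space of their Taylor series at $y$, without constant term.

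The local product structure of $m_F$ gives a measure class on $\mathsf S$. It is preserved by Poincaré maps and corresponds to the law of the past.

**Proposition 4.3.** *Suppose that, for some $y$, a nonzero series belongs to $\mathcal Q_y(x)$ for a set of $x$ of positive measure. Then $\phi$ has a stable linear factor.*

*Proof.* Let $q\ge1$ be the largest dimension, over all transversals and all $y$, of a space contained in $\mathcal Q_y(x)$ for a set of $x$ of positive measure. It is attained by some coded future $y_0$ and some set of pasts $X_0$.

*Step 1: spreading the coincidence.* Let $W_n$ consist of the last $n$ letters of a typical element of $X_0$. By martingale convergence, the proportion of pasts $x$ with $xW_n\in X_0$ tends to $1$. By equivariance, the spaces $\mathcal Q_{W_ny_0}(x)$ contain a common space of dimension $q$ for all these $x$. Moreover, the futures $W_ny_0$ visit every cylinder infinitely often.

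Let $\mathsf U\times\mathsf S$ be any transversal. Every open subset of $\mathsf U$ contains an open set $O$ such that some forward Poincaré map sends $O\times\mathsf S$ into the interior of a rectangle. Hence every $y\in\mathsf U$ is a limit of points $y_n$ at which a space of dimension $q$ lies in $\mathcal Q_{y_n}(x)$ for a proportion of $x\in\mathsf S$ tending to $1$.

For fixed $x_1,\dots,x_N$, the intersection $\bigcap_i\mathcal Q_y(x_i)$ is isomorphic to
$$\Big\{(v_i)\in\prod_i\mathcal Q(x_i)\ :\ d(v_i-v_1)\text{ is flat at }y\text{ for all }i\Big\}.\tag{4.1}$$
Its dimension is upper semicontinuous in $y$. By Fatou's lemma, for every $y$ this dimension is at least $q$ for almost every tuple.

Let $E_y$ be the largest space contained in $\mathcal Q_y(x)$ for almost every $x$. For an independent random sequence $(x_i)$, the intersections $\bigcap_{i\le N}\mathcal Q_y(x_i)$ almost surely stabilize at $E_y$. So $\dim E_y\ge q$. By maximality, $\dim E_y=q$, and $E_y$ does not change when $\mathsf S$ is shrunk. It is therefore independent of the transversal.

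*Step 2: local constancy.* Fix $y_1$, and a countable dense subset of $\mathsf U$ containing it. Choose a sequence $(x_i)$ which is typical for every point of this set. By semicontinuity, (4.1) has dimension at least $q$ for all $y$ and $N$.

For large $N$ and $d$, the conditions $\mathrm J^d_y\,d(v_i-v_1)=0$, $i\le N$, define a space of dimension $q$ at $y_1$. They therefore define a space of dimension exactly $q$ at all nearby points, and the conditions of order $d+1$ define the same space. By Lemma 2.2(1), this space is independent of $y$.

So there is a subspace $E\subset\mathcal Q(x_1)$ of dimension $q$ whose Taylor series form $E_y$ at all points of our dense set near $y_1$. For fixed $x$, the condition that these series lie in $\mathcal Q_y(x)$ is closed in $y$. Hence they form $E_y$ for all $y$ near $y_1$. The spaces $E$ define a stable linear factor. ∎

### 4.3 Non-concentration of the iterates

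For words $X$ and $U$, the *box* $[X.U]$ is the set of pairs $(x,y)$ such that $x$ ends with $X$ and $y$ begins with $U$. Writing $\psi(x,y)$ for $\psi(\pi(x,y))$, define
$$\Delta_\psi(X,U)=\sup\big|\psi(x,y)-\psi(x,y')-\psi(x',y)+\psi(x',y')\big|,$$
where the supremum is over the box.

**Proposition 4.4.** *Suppose that $\phi$ has no linear factor. There are $C_2,c>0$ such that the following holds for all large $K$ and then all large $m$.*

*Let $\psi\in\Psi$, and let $X',U',U$ have length $3m$. Suppose that $\Delta_\psi(X',U')\le e^{-Km}$, and that the derivative of $\psi$ along unstable plaques has norm at least $e^{-m}$ on $[X'.U']$. Let $x$ end with $X'$, and put $g(y)=\psi(x,U'y)$. If a set $\mathcal W$ of words of length $n=C_2m$ satisfies*
$$\operatorname{osc}_U(S_Wg-S_{W'}g)\le e^{-Km}\qquad(W,W'\in\mathcal W),$$
*then $\sum_{W\in\mathcal W}\mu[W]\le e^{-cm}$.*

*Proof.* Steps 1 and 2 depend on an integer $L$, which is fixed in Step 3. We choose $C_2$ large in terms of $L$, and then $K$ large in terms of both. The constants in exponents never depend on $K$.

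*Step 1: a formal first integral.* For each vertex, choose a word $I$ such that $u_x[I]\subset\operatorname{int}P_x$ for all $x$. Choose similar words for pasts. Replace $x$ by a past in which $X'$ is preceded by such a word. This changes the bound in the hypothesis to $3e^{-Km}$. By the avoidance principle, we may also assume that every $W\in\mathcal W$ contains a word $I$ among its first $m$ letters.

Let $p=\pi(x,U'y)$ with $y\in[W]$. Since the foliations are Hölder, the image of the box contains a Euclidean ball $B(p,2\delta)$, with $\delta=e^{-Cm}$. Let $\beta$ be the function on this ball which equals $\psi$ on the plaque of $x$ and is constant on stable plaques. It is Hölder. On each unstable plaque, it differs from $\psi$ by a constant plus $O(e^{-Km})$.

We use the Fourier argument of de la Llave, Marco and Moriyón [LMM86]. It rests on the fact, proved there, that the conditional densities of volume on stable and unstable plaques are uniformly smooth along the plaques. Let $\chi$ be a cutoff supported in $B(p,2\delta)$ and equal to $1$ on $B(p,\delta)$. A linear phase $\omega$ has derivative at least $c|\omega|$ along one of the two families of plaques. Integrating by parts along that family gives
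$$|\widehat{\chi\beta}(\omega)|\le C_N(1+\delta|\omega|)^{-N}+Ce^{-Km}\qquad\text{for every }N.$$
Given $r$, truncate smoothly at frequency $e^{Km/(2r+\dim M)}$. The result is a function $\widetilde\beta$ with
$$\|\widetilde\beta\|_{C^{2r}}\le e^{Cm},\qquad\|\widetilde\beta-\chi\beta\|_\infty\le e^{Cm-cKm}.$$
The second bound uses the Hölder continuity of $\beta$. By interpolation, on $B(p,\delta/2)$ the derivatives of $\widetilde\beta-\beta$ of order at most $r$, along stable plaques and along the plaque of $x$, are at most $e^{-cKm}$.

Take the $L$-jet of $\widetilde\beta$ along the plaque of $x$, and replace its zeroth coefficient by $\psi$. Push it forward through $U'$ and the first $n_0=Cm$ letters of $W$, where $n_0$ is large enough for the jet to be defined on all of $B^u$. Indexing time by the letters of $W$, we obtain jets $G^j$, $n_0\le j\le n$. The coefficient $G_0^j$ represents $S_{W|j}g$, and
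$$\|G^{n_0}\|_{r'}\le e^{Cm},\qquad\operatorname{def}G^j\le e^{-cKm}.$$
Here $r'$ is as large as Lemma 4.1 will require, and the constant in the first bound does not depend on $C_2$.

*Step 2: tempered times.* The numbers $o_j$ make sense for all $0\le j\le n$. They decrease, and $o_j\ge ce^{-m}\Lambda^{-j-3m}$. Call $j$ *tempered* for $W$ if
$$o_{j-i}\le e^{A_0i}o_j\qquad\text{for all }i\le j.$$
By the maximal inequality, there is $A_0$, independent of $L$, such that at least $n/4$ of the times in $[n/2,n]$ are tempered.

Apply Lemma 4.1 with $\vartheta=e^{-A_0-1}\Lambda^{-4}$. The initial term is negligible when $C_2$ is large, and the defects are negligible when $K$ is large. So, at a tempered time $j\ge n/2$ and for $i,l\le L$, the truncation of $G^{j-i}$ at order $l$ satisfies
$$\|G^{j-i}\|_l\le C_le^{A_0i}o_j,\qquad\operatorname{def}G^{j-i}\le e^{-cKm}o_j,\tag{4.2}$$
where $C_l$ does not depend on $L$.

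Suppose that $W,W'\in\mathcal W$ are both tempered at $j$ and have the same suffix $V$ after time $j$. Let $v,v'$ be the extensions of their phases at time $j$ which are constant on stable plaques. We view them on a reference plaque, fixed for each vertex. Put
$$h=(v-v')/\max(o_j,o'_j),$$
and let $y$ be a point coded by a future beginning with $VUI$. The cylinder $[VU]$ contains a ball of radius $e^{-Cm}$ about $y$, on which $h$ has oscillation at most $e^{-cKm}$.

Fix $l$, and let $L$ be large. By (4.2) and Lemma 4.2, $h$ is within $e^{-cKm}$ of a function whose differential has $C^{2l}$ norm at most $C_l$. By interpolation on the small ball, the derivatives of this function of orders $1,\dots,l$ at $y$ tend to $0$ as $m\to\infty$. Hence, on a fixed neighbourhood of $y$,
$$|h(u)-h(y)|\le C_l|u-y|^l+o(1)\qquad(m\to\infty).\tag{4.3}$$

*Step 3: few words can precede a given suffix.* Let $\mathcal A(V)$ be the set of words $a$ of length $L$ such that some $W\in\mathcal W$ ends with $aV$ and is tempered at the start of $V$. Here $|V|\le n/2$. We claim that, for every $\epsilon_0>0$, there is $L$ such that $\sum_{a\in\mathcal A(V)}\mu[a]\le\epsilon_0$ for all large $K$ and $m$.

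Suppose not, and take counterexamples with $L\to\infty$ and $m$ growing fast enough. In each, select one word of $\mathcal W$ which contributes to $\mathcal A(V)$. By (4.2), after passing to a subsequence, the points $y$ converge, and so do the pasts and the normalized jets $G^{j-i}/o_j$ of the selected words, modulo constants, for every $i$.

The limit jets have all orders and zero defect. They form a backward orbit of growth $O(e^{A_0i})$ in every norm. By Lemma 4.2, their zeroth coefficients define a nonconstant element $v_*$ of a space $\mathcal Q$, for a value of $A$ depending only on $A_0$.

The pasts which end with a word of $\mathcal A(V)$ in infinitely many of the counterexamples form a set of measure at least $\epsilon_0$. For each such past $x$, the same argument along a further subsequence gives a nonconstant $v_x\in\mathcal Q(x)$. By (4.3), a nontrivial linear combination of $v_*$ and $v_x$ is flat at the limit point $y$. Neither function is flat there, so the Taylor series of $v_*$ is nonzero and belongs to $\mathcal Q_y(x)$. Proposition 4.3 now produces a linear factor. This contradiction proves the claim.

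*Step 4: counting.* For each $W\in\mathcal W$, some residue class modulo $L$ contains at least $n/(4L)$ tempered times in $[n/2,n]$. Read $W$ from right to left. At each of these times, the next $L$ letters lie in a set $\mathcal A(V)$ determined by the letters already read. For small $\epsilon_0$, this has conditional probability at most $1/16$. Summing over the possible sets of times,
$$\sum_{W\in\mathcal W}\mu[W]\le CL\,2^{n/(2L)}\,16^{-n/(4L)}\le e^{-cm}.\qquad∎$$

## 5. Consequences for equilibrium states

We first prove decay on a single box.

**Proposition 5.1.** *Suppose that $\phi$ has no linear factor. For every large $K$ there is $c>0$ such that the following holds for large $m$ and $e^{2Km}\le\xi\le e^{3Km}$. Let $\psi\in\Psi$, and let $X,U$ have length $m$. Suppose that the derivative of $\psi$ along unstable plaques has norm at least $e^{-m}$ throughout $[X.U]$, or that the same holds along stable plaques. Then*
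$$\big|\mathbb E\big(e^{i\xi\psi}\mid[X.U]\big)\big|\le e^{-cm}.$$

*Proof.* After reversing time if necessary, we may assume the unstable case. By (2.1), we may treat $x$ and $y$ as independent, conditioned on $X$ and on $U$ respectively, at the cost of $O(\theta^m)$.

Put $g_x=\psi(x,\cdot)$. Let $X'$ be the last $3m$ letters of $x$, and let $U'=y|3m$. It suffices to bound the expectation of $|\mathbb E(e^{i\xi g_x}\mid U')|^2$. We use Theorem 3.2 with a small $\eta$, and split the expectation into two parts.

*First part: $\Delta_\psi(X',U')>e^{-Km}$.* Fix $U'$, and a set $\mathcal B\subset\mathcal G$ of $\operatorname{osc}_{U'}$-diameter at most $1/\xi$. We claim that
$$\mathbb P_x\big(g_x\in\mathcal B,\ \Delta_\psi(X',U')>e^{-Km}\big)\le e^{-c_1m},\tag{5.1}$$
where $c_1$ does not depend on $\eta$.

Apply Proposition 3.1 to the reversed flow, with $B=K+4$ and $\epsilon=1/2$. Outside an exponentially unlikely event, $x$ has at least $m/2$ good times $j\in[2m,3m]$.

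For $x$ in the event (5.1), choose $y,y'\in[U']$ such that $h=\psi(\cdot,y)-\psi(\cdot,y')$ has oscillation greater than $e^{-Km}$ on the pasts ending with $X'$. Its oscillation $\omega_j$ on the past cylinder of depth $j\le3m$ is then also greater than $e^{-Km}$. At a good time, (3.1) shows that $h$ has oscillation at most $\omega_j/8$ on every subcylinder of a fixed relative depth $L$.

On the pasts $x'$ with $g_{x'}\in\mathcal B$, the function $h$ stays in an interval of length $1/\xi<\omega_j/8$. So one of these subcylinders contains no such past. The existence of a subcylinder with this last property depends only on the letters read so far. The avoidance principle gives (5.1).

By Theorem 3.2 and (5.1), the first part contributes at most $2e^{-cm}+e^{(\eta-c_1)m}$.

*Second part: $\Delta_\psi(X',U')\le e^{-Km}$.* Write $y=U'Wy'$ with $|W|=C_2m$, and let $U''=y'|3m$. By (2.1) and the Cauchy–Schwarz inequality,
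$$|\mathbb E(e^{i\xi g_x}\mid U')|^2\le C\theta^m+\mathbb E_{W,U''}\big|\mathbb E\big(e^{i\xi S_{U'W}g_x}\mid U''\big)\big|^2 .$$
By Theorem 3.2(1), the right-hand side is at most
$$Ce^{-cm}+C\,\mathbb P\big(S_{U'W}g_x\in\mathcal S_{y'}\big).$$
By Theorem 3.2(2) and Proposition 4.4, the last probability is at most $Ce^{-cm}+Ce^{(\eta-c_2)m}$, where $c_2$ does not depend on $\eta$.

Choosing $\eta<\min(c_1,c_2)$ completes the proof. ∎

**Lemma 5.2.** *A flow with a linear factor has a global cross-section.*

*Proof.* We may assume that the factor is stable. It is a flat vector bundle over $M$. The oscillation on a small unstable ball of fixed radius about $p$ defines a continuous norm on the fibre at $p$. Parallel transport along $\phi_t$ contracts this norm uniformly to zero as $t\to+\infty$.

Equip the bundle with a smooth metric. The logarithm of the absolute determinant of parallel transport along a path is the integral of a closed $1$-form $\beta$. For large $T$, the closed form $\int_0^T\phi_t^*\beta\,dt$ is therefore negative on the generator of the flow. A small perturbation of this form has rational periods. It defines a fibration over the circle whose fibres are global cross-sections [Sc57]. ∎

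*Proof of Theorems 1.1 and 1.4.* By Lemma 5.2, it remains to prove decay when $\phi$ has no linear factor. Fix $K\ge\log(1/\theta)$ as in Proposition 5.1, and choose $r\ge2$ with $\theta^r\le e^{-4K}$.

We may assume that $\xi$ is large and positive. After rescaling $\psi$ and $\xi$ by a factor depending on $R$, all partial derivatives of $\psi$ of order at most $r$, in flow box coordinates $(u,s,t)$, are at most $1$. Put $m=\lfloor\log\xi/(2K)\rfloor$.

Cut the suspension space into pieces $[X.U]\times J$, where $|X|=|U|=m$ and $J$ is an interval of length $\theta^m$. The pieces which meet the roof have total measure $O(\theta^m)$. On each other piece, $\chi$ is constant up to $O(\theta^{\alpha m})$.

Consider a piece which meets the support of $\chi$. Throughout this piece, the derivative of $\psi$ is at least $c(R)$ in the flow direction, or along unstable plaques, or along stable plaques.

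In the first case, integration by parts in $t$ bounds the mean of $e^{i\xi\psi}$ on the piece by $C(\xi\theta^m)^{-1}\le C\xi^{-1/2}$.

In the other two cases, fix $t$ and replace $\psi(\cdot,\cdot,t)$ by its Taylor polynomial of degree $r-1$ at a point of the box. This polynomial belongs to $\Psi$, and the error in the phase is $O(\xi\theta^{rm})=O(e^{-Km})$. Proposition 5.1 bounds the mean by $Ce^{-cm}$.

Summing over the pieces gives the bound $C\xi^{-\alpha\varepsilon}$, where $\varepsilon$ depends only on $\phi$ and $F$. ∎

**Remark 5.3.** Let $f$ be a $C^\infty$ Anosov diffeomorphism of a torus, and suppose that its suspension has a linear factor. The mapping torus has first Betti number one. So the integral of the form $\beta$ above, over an orbit of period $n$, equals $bn$ for a fixed $b\ne0$.

The monodromy along a periodic orbit is invertible, while flat germs contract superexponentially. The fibre of the factor therefore embeds in a space of finite jets, and the eigenvalues of the monodromy are monomials in the multipliers of the orbit. Hence $b$ lies in the rational span of the Lyapunov exponents of every periodic orbit.

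Consequently, if the exponents of two periodic orbits span rational subspaces of $\mathbb R$ with zero intersection, then every Hölder equilibrium state of $f$ has power Fourier decay.
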